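\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\Cone}{\mathbf{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Op}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title{Entire translating graphs asymptotic to minimizing cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study entire translating graphs of mean curvature flow in $\Real^{n+1}$, $n\ge 8$. We prove that every regular, strictly stable and strictly minimizing hypercone in $\Real^n$ is the blow-down of a one-parameter family of entire translating graphs, none of which is convex. For the Simons cone and all other minimizing quadratic cones, we show that this family contains, up to translation, every entire translating graph with that blow-down. In particular these graphs have the symmetries of the cone.
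\end{abstract}

\maketitle

\section{Introduction}

A family of hypersurfaces moves by mean curvature if its normal velocity equals its mean curvature vector. The solutions that move by a translation arise as models of type-II singularities \cite{HuS}. The graph $\Sigma=\{(x,t):t=u(x)\}\subset\Real^n\times\Real$ translates downwards with unit speed if and only if
\begin{equation}\label{te}
\div\left(\frac{Du}{\sqrt{1+|Du|^2}}\right)=-\frac{1}{\sqrt{1+|Du|^2}}.
\end{equation}

Shahriyari \cite{Sh} derived a curvature estimate for translating graphs in $\Real^3$ from their stability, and used it to show that a complete one is defined over a plane, a half-plane or a strip. Spruck and Xiao \cite{SX} proved that these graphs are convex, and Hoffman, Ilmanen, Mart\'in and White \cite{HIMW} classified them. In higher dimensions Wang \cite{Wa} found entire convex solutions that are not radial. The translators whose blow-down is a shrinking cylinder have been classified by Bamler and Lai \cite{BL}.

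From $n=8$ on, the blow-down may instead be a static minimal cone. Recently D\'avila, del Pino and Wei \cite{DDW} constructed a family of entire solutions of \eqref{te} that are not convex. Their method is a singular perturbation of the minimal graph of Bombieri, De Giorgi and Giusti \cite{BDG}, which is built on the Simons cone. This raises the two questions on which a classification in high dimensions depends. Which cones occur, and which translating graphs belong to a given cone?

Let $\Cone\subset\Real^n$ be a non-flat area-minimizing hypercone, smooth away from the origin, with sides $E_+$ and $E_-$. We say that $u$ has \emph{blow-down} $\Cone$ if
\[
\rho^{-2}u(\rho x)\to\pm\infty\quad\text{locally uniformly on }E_\pm\text{ as }\rho\to\infty .
\]
The Hardt--Simon foliation of $\Cone$ consists of the level sets of a function $\sigma$, which is homogeneous of some degree $p>2$. Put $N=n+1-2p$.

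In this work we first prove (Theorem \ref{exist}) that if $\Cone$ is strictly stable and strictly minimizing, then for every $a>0$ there is an entire solution of \eqref{te} with
\begin{equation}\label{intro}
u(x)=\frac{\sigma(x)}{a}-\frac{|x|^2}{2N}+O\big((1+|x|^2+|\sigma(x)|)^{1-\eta}\big)
\end{equation}
for some $\eta>0$. No symmetry of $\Cone$ is required, and $a$ need not be large or small. The hypotheses hold, for instance, for all minimizing quadratic cones and for the isoparametric cones from which Simon \cite{Si} built entire minimal graphs.

We then prove (Theorem \ref{class}) that when $\Cone$ is a minimizing quadratic cone, every entire solution with blow-down $\Cone$ is a translate of exactly one of these solutions. No rate of convergence, growth bound or symmetry is assumed. This is the analogue for translators of the theorem of Simon and Solomon \cite{SS} on minimal hypersurfaces. For other cones we obtain only a uniqueness criterion (Proposition \ref{uniq}), and we do not treat cones that fail to be strict or have non-isolated singularities.

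Both theorems rest on one estimate (Proposition \ref{key}). On a translating graph close to $\Cone\times\Real$, the function $\sigma$ is uniformly close to a solution of a linear heat equation on the cone, even near the singular axis. This replaces matched asymptotic expansions. Perturbed leaves of the foliation were used as barriers in non-concentration estimates for minimal hypersurfaces by Sz\'ekelyhidi \cite{Sz} and by Edelen and Sz\'ekelyhidi \cite{ESz}; see also \cite{ES}. The topological selection of finitely many modes follows an idea of Vel\'azquez \cite{Ve} (see also \cite{Ch,St}), and our treatment of rotations follows Allard and Almgren \cite{AA}.

\section{Stability of minimizing cones}

For a minimal hypersurface $M$ let $L_M=\Delta_M+|A_M|^2$. On $\Cone$ let $r=|x|$, and let $\nu$ be the unit normal pointing into $E_+$. Let $\varphi_1>0,\varphi_2,\dots$ be the eigenfunctions of $-\Delta-|A|^2$ on the link, with eigenvalues $\lambda_1<\lambda_2\le\cdots$. We assume throughout that $\Cone$ is \emph{strictly stable}, that is, $\lambda_1>-(n-3)^2/4$. Let $\gamma_j$ be the larger root of $\gamma_j(\gamma_j+n-3)=\lambda_j$, and set
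\[
\gamma=\gamma_1,\qquad p=1-\gamma,\qquad N=n-1+2\gamma,\qquad \Phi=r^\gamma\varphi_1 .
\]
Strict stability gives $N>2$. The inequality $\lambda_1\le-(n-2)$ of Simons \cite{Sim} gives $p>2$.

We write $A\lesssim B$ for $A\le CB$. The letters $\alpha,\eta$ denote small positive exponents, which may decrease from line to line. Constants depend only on $\Cone$ and on the displayed exponents, except in Sections \ref{sec:ex} and \ref{sec:cl}, where they may also depend on $a$ or on the given entire solutions.

\begin{thm}[Hardt--Simon {\cite[Theorems 2.1 and 3.2]{HS}}]
Each of $E_\pm$ contains a smooth area-minimizing boundary $S_\pm$, unique up to dilation, which meets every ray in $E_\pm$ once and transversally. The strictly stable cone $\Cone$ is strictly minimizing if and only if, after dilations, both $S_\pm$ are outside a compact set normal graphs over $\Cone$ of functions $\pm\Phi+O(r^{\gamma-\eta})$.
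\end{thm}

We assume from now on that $\Cone$ is strictly minimizing. By interior estimates the expansion can be differentiated. Define $\sigma=\pm\lambda^p$ on $\lambda S_\pm$ and $\sigma=0$ on $\Cone$. Then $\sigma$ is $C^1$ and homogeneous of degree $p$, and $|D\sigma|$ is comparable to $|x|^{p-1}$. At $x=y+v\nu(y)$, with $y\in\Cone$ and $|v|/r$ small,
\begin{equation}\label{sigma}
\sigma=\Phi^{-1}v\,\big(1+O((|v|/r)^\eta)\big),\qquad D\sigma=\Phi^{-1}\big(\nu+O((|v|/r)^\eta)\big).
\end{equation}
We orient the leaves $S_m=\{\sigma=m\}$ by $D\sigma$. They have bounded geometry at scale $|x|$, and $|D\sigma|^{-1}$ is a positive Jacobi field on each of them. Any two leaves with $|m|\le s$ are at Hausdorff distance $\lesssim s^{1/p}$.

Let $\D\tau=\Phi^{-1}L_\Cone(\Phi\tau)=\Phi^{-2}\div(\Phi^2\nabla\tau)$. Then
\[
\D r^b=b(b+N-2)r^{b-2},\qquad \D h_j=0\quad\text{for } h_j=r^{d_j}\varphi_j/\varphi_1,\ \ d_j=\gamma_j-\gamma .
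\]

\begin{lem}\label{G}
For $b>2-N$, $b\neq0$, there is a smooth positive function $G_b$ on $\Real^n\setminus\{0\}$, homogeneous of degree $\gamma+b$, such that $b\,L_{S_m}G_b\gtrsim|x|^{\gamma+b-2}$ on every $S_m$.
\end{lem}

\begin{proof}
Let $S$ be one of $S_\pm$, and let $\psi=|D\sigma|^{-1}$. The operator $\D_Sf=\psi^{-1}L_S(\psi f)$ has no term of order zero. Extend $r^b\Phi$ to a conical neighborhood of $\Cone$, constant along normals, and call the extension $F$. It satisfies the required inequality on $\Cone$, and hence on $S$ for large $|x|$.

There $f=F/\psi$ is comparable to $|x|^b$. If $b>0$, replace $f$ by a convex smoothing of $\max(f,c)$ with $c$ large. If $b<0$, replace it by a concave smoothing of $\min(f,c)$ with $c>0$ small. Extended by the constant $c$, this is a positive function on $S$ with $b\,\D_Sf\ge0$, and the inequality is strict outside a compact set.

Solving a Dirichlet problem and cutting off, we find a compactly supported $f_0$ with $b\,\D_Sf_0>0$ on that compact set. For small $\eps>0$, extend $\psi(f+\eps f_0)$ homogeneously to $E_\pm$. The result equals $F$ near $\Cone$, so it is smooth across $\Cone\setminus\{0\}$.
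\end{proof}

For $X=(x,t)$ put $|X|=\max(|x|,|t|^{1/2})$, and let $Q_\rho=\{|X|<\rho\}$. Fix $\beta=(N-2)/4$. A function $\tau$ on $(\Cone\setminus\{0\})\times\Real$ is \emph{caloric} in $Q_\rho$ if $\tau_t=\D\tau$ there and $r^\beta\tau$ is bounded. A \emph{caloric polynomial} is a solution which is a finite sum of terms $t^kr^{2i}h_j$. Such a term has degree $d_j+2i+2k$, and these degrees are called \emph{exceptional}. The main example is
\[
U=t+\frac{r^2}{2N}.
\]
We regard caloric polynomials as functions on $\Real^n\times\Real$. To do so we put $r=|x|$ and, for $j\ge2$, extend $\varphi_j/\varphi_1$ to the sphere by nearest point projection and a cutoff in the distance to the link.

\begin{lem}\label{taylor}
Let $\tau$ be caloric in $Q_1$ with $|\tau|\le r^{-\beta}$, and let $\mu>0$ be non-exceptional. There is a caloric polynomial $P$ of degree less than $\mu$, with coefficients $\lesssim1$, such that $|\tau-P|\lesssim|X|^\mu$ in $Q_{1/2}$.
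\end{lem}

\begin{proof}
We use the measure $\Phi^2\,d\mathcal H^{n-1}$, whose radial part is $r^{N-1}dr$. Since $2\beta<N-2$, the function $\tau$ has finite energy. After mollifying in $t$ we may integrate by parts across the vertex. The usual energy estimates and Hardy's inequality then bound $r^{-1}\partial_t^k\tau(\cdot,t)$ in $L^2$ on smaller cylinders, for every $k$. Interior estimates give $|\partial_t^k\tau|\lesssim r^{-(N-2)/2}$.

The indicial roots of $\D$ are $d_j$ and $2-N-d_j$. Separation of variables \cite{CHS} therefore gives the following. If $|w|\lesssim r^{-(N-2)/2}$ and $|\D w|\lesssim r^{b-2}$, where $b>-(N-2)/2$ is not a root, then $w=\sum_{d_j<b}c_jh_j+O(r^b)$.

We apply this repeatedly to $\D\partial_t^k\tau=\partial_t^{k+1}\tau$, using that $\D(r^{2i}h_j)$ is a nonzero multiple of $r^{2i-2}h_j$ for $i\ge1$. We obtain
\[
\tau=\sum_{d_j+2i<\mu}c_{ij}(t)\,r^{2i}h_j+O(r^\mu),
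\]
and the same expansion for each $\partial_t^k\tau$. The $c_{ij}$ have bounded derivatives, and $c_{i+1,j}$ is a fixed multiple of $c_{ij}'$. Now expand the $c_{ij}$ at $t=0$.
\end{proof}

The lemma applies at every point of the axis $\{0\}\times\Real$. Together with interior estimates, it bounds $\tau$ in the parabolic H\"older space $C^\alpha$ on smaller cylinders. By scaling, it also shows that a caloric function on $\Cone\times\Real$ of polynomial growth is a caloric polynomial.

\begin{lem}\label{approx}
Let $\varrho>0$ be small, and suppose that on $\overline{Q_\rho}\cap\{r\ge\varrho^2\rho\}$
\[
|f|\le s(\rho/r)^\beta,\qquad |f_t-\D f|\le s\varrho\rho^{-2}.
\]
Then there is a caloric $\tau$ in $Q_\rho$ with $|\tau|\le s(\rho/r)^\beta$, and with $|f-\tau|\lesssim s\varrho^\alpha$ for $r\ge\varrho^{5/4}\rho$.
\end{lem}

\begin{proof}
Extend $f$ continuously to all $r>0$, keeping the first bound. Solve the heat equation on $Q_\rho\cap\{r>r'\}$ with parabolic boundary values $f$, and let $r'\to0$. The bound on $\tau$ holds because $r^{-\beta}$ is a supersolution. Since $\D r^{-4\beta}=0$, the maximum principle on $\{r\ge\varrho^2\rho\}$ gives
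\[
|f-\tau|\le 2s\varrho^{-2\beta}(\varrho^2\rho/r)^{4\beta}+s\varrho(1+t/\rho^2).\qedhere
\]
\end{proof}

\begin{lem}\label{sum}
Let $b_1<b_2<b$. Suppose that for large $k$ the functions $\tau_k$ are caloric in $Q_{2^k}$, and satisfy $|\tau_k|\lesssim2^{kb}$ and $|\tau_{k+1}-\tau_k|\lesssim2^{kb_1}$ there. Then there is a caloric polynomial $P$ of degree at most $b$ with $|\tau_k-P|\lesssim2^{kb_2}$ in $Q_{2^{k-1}}$. If $b<0$, then $P=0$.
\end{lem}

\begin{proof}
If $b_1<0$, let $P=\lim\tau_k$. Otherwise we may assume that $b_2$ is non-exceptional. Let $T_j$ be the polynomial of degree less than $b_2$ which Lemma \ref{taylor} assigns to $\tau_{j+1}-\tau_j$, and put
\[
P=\tau_k-\sum_{k_0\le j<k}T_j+\sum_{j\ge k}(\tau_{j+1}-\tau_j-T_j)\quad\text{in }Q_{2^{k-1}}.
\]
This does not depend on $k$, and the $j$-th term of either sum is $\lesssim2^{jb_1+(k-j)b_2}$. The first sum is thus $\lesssim2^{kb_2}$, and so is the second. In both cases $P$ is caloric on $\Cone\times\Real$ and $\lesssim2^{kb}$ on $Q_{2^{k-1}}$, so it is a polynomial.
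\end{proof}

\section{Curvature estimate}

Let $M\subset\Real^n$ be a minimal hypersurface. The horizontal normal graph $\{(y+v(y,t)\nu(y),t)\}$ over $M\times\Real$ is a translator if and only if
\begin{equation}\label{v}
v_t=L_Mv+v_{tt}+\mathcal Q(v).
\end{equation}
Suppose that $M$ has bounded geometry at scale $\ell$, and put $[v]=\sum_{i+k\le2}\ell^{i+k-1}|\nabla^i\partial_t^kv|$. Then $\mathcal Q(0)=0$, and for small $[v]$ and $[v']$ we have
\[
|\mathcal Q(v)-\mathcal Q(v')|\lesssim\ell^{-1}([v]+[v'])[v-v'].
\]
A hypersurface is a \emph{strict supersolution} if \eqref{v} holds with ``$>$''. A translator cannot touch it from the side of smaller $v$.

\begin{lem}\label{reg}
Let $x_0\in S_m$ and $\ell=c_1|x_0|\ge1$, where $c_1$ is a small constant. Let $u$ solve \eqref{te} in $B_{2\ell}(x_0)$. Suppose that, outside the $\delta\ell$-neighborhood of $S_m$, we have $u\ge t_0+4\ell^2$ on the positive side and $u\le t_0-4\ell^2$ on the negative side. If $\delta$ is small, then in $B_\ell(x_0)\times(t_0-\ell^2,t_0+\ell^2)$ the graph $\Sigma$ is a horizontal normal graph over $S_m\times\Real$, with
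\[
|\nabla^i\partial_t^kv|\lesssim\delta\ell^{1-i-2k}.
\]
\end{lem}

\begin{proof}
The vertical translates of $\Sigma$ form a mean curvature flow in $\Real^{n+1}$. In a ball of radius comparable to $\ell$, and for a time comparable to $\ell^2$, this flow stays in a thin slab and separates its two sides.

The upward unit normal, extended by vertical translation, has positive divergence. Hence enlarging the subgraph in a compact set does not decrease its perimeter. Comparison with the union of the subgraph and a piece of the slab shows that the area ratios, and so the local Gaussian density ratios, are at most $1+o(1)$ as $c_1,\delta\to0$.

White's local regularity theorem \cite{Wh} now bounds the curvature by $C/\ell$, and the area bound leaves only one sheet. The flow is then a normal graph solving a uniformly parabolic equation. Its time derivative is $\partial_t$, so the estimates follow from Schauder theory.
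\end{proof}

The same argument gives interior estimates, with the same scaling, for the difference of two such graphs.

We say that $\Sigma$ is \emph{$s$-trapped in $Q_\rho$} if $\pm u\ge\rho^2$ on $B_\rho\cap\{\pm\sigma>s\}$. Then $|\sigma|\le s$ on $\Sigma\cap Q_\rho$. If $s\rho^{-p}$ is small, the two sets $B_\rho\cap\{\pm\sigma>s\}$ are connected. So the converse holds as soon as $u$ has the right sign at one point of each. Below, this sign is always inherited from a larger scale or from the boundary values.

Suppose that $\Sigma$ is $s$-trapped in $Q_\rho$ with $s\ge1$. In the part of $Q_{3\rho/4}$ where $sr^{-p}$ is small, Lemma \ref{reg} writes $\Sigma$ as a graph $v$ over $\Cone\times\Real$, with $|\nabla^i\partial_t^kv|\lesssim sr^{\gamma-i-2k}$. By \eqref{sigma} and \eqref{v}, the function $f=v/\Phi$ satisfies
\begin{equation}\label{f}
|f|\lesssim s,\qquad |f_t-\D f|\lesssim sr^{-2}(r^{-2}+sr^{-p}),\qquad |\sigma-f|\lesssim s(sr^{-p})^\eta .
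\end{equation}
Near the axis we use barriers instead.

\begin{lem}\label{barrier}
There are $\eps_0,c_0>0$ with the following property. For $\ell\ge1$, $0<\eps\le\eps_0$ and $m\ne0$, let $\Gamma(m)$ be the normal graph of $-\eps|m|G_1/\ell$ over $S_m\cap B_{2\ell}$. Then $|\sigma-m|\lesssim\eps|m|$ on $\Gamma(m)$. If $\kappa=c_0\eps/\ell^2$ and
\[
m(t)=k\cosh\kappa(t-t_0)\quad\text{or}\quad m(t)=-k/\cosh\kappa(t-t_0),\qquad k>0,
\]
then $\bigcup_t\Gamma(m(t))\times\{t\}$ is a strict supersolution.
\end{lem}

\begin{proof}
The first claim follows from $|D\sigma|\,G_1\lesssim|x|$. For the second, fix a height $t$, and write the nearby part of the hypersurface as a graph $v$ over the fixed leaf $S_{m(t)}$. Put $\xi=\eps|m|\,|x|^{-p}/\ell$. Since $|m|\lesssim|x|^p$ on the leaf, we have $\xi|x|\lesssim\eps$. At height $t$, Lemma \ref{G} gives $-Lv\gtrsim\xi$.

We have $|m'|\le\kappa|m|$ and $|m''|\le\kappa^2|m|$, and the leaves move with normal speed comparable to $|m'|\,|x|^\gamma$. Hence $|v_t|+|v_{tt}|\lesssim c_0\xi$. At scale $|x|$ we also have $[v]\lesssim\xi|x|$, so $|\mathcal Q(v)|\lesssim\eps\xi$. Choose $c_0$ and $\eps_0$ small.
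\end{proof}

\begin{lem}\label{slave}
Let $\ell\ge1$, $0<\eps\le\eps_0$, $0<s\le\ell^p$ and $|c|\le2s$. Let $I=[t_0-T,t_0+T]$, where
\[
T\ge C_0\,\eps^{-1}\ell^2\log(\ell^p/\eps s)
\]
and $C_0$ is a large constant. Let $\Sigma$ be a translating graph over a neighborhood of $\overline{B_{2\ell}}$. Suppose that $|\sigma|\le s$ on $\Sigma\cap(B_{2\ell}\times I)$, and that $|\sigma-c|\le\eps s$ on the part of this set where $|x|\ge\ell/2$. Then $|\sigma-c|\lesssim\eps s$ on $\Sigma\cap(B_{2\ell}\times\{t_0\})$.
\end{lem}

\begin{proof}
The two sides of the cone play the same role, so we prove only the upper bound. We begin with an observation. Let a translator satisfy $\sigma\le2s$ in $\overline{B_\ell}\times I$, and $\sigma\le c'$ on $\partial B_\ell\times I$, where $0<c'\le3s$. Then
\begin{equation}\label{slide}
\sigma\le(1+C\eps)c'
\end{equation}
at every height $t_1$ at distance at least $C\kappa^{-1}\log(6s/c')$ from $\partial I$. To see this, take $m=k\cosh\kappa(t-t_1)$ in Lemma \ref{barrier}, and decrease $k$ from a large value to $(1+C\eps)c'$. A first contact cannot occur on $\partial B_\ell$, on $\partial I$ or in the interior.

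If $c\ge-2\eps s$, we apply \eqref{slide} with $c'=\max(c+\eps s,\eps s)$ and are done.

Suppose that $c<-2\eps s$. We first move $\Sigma$ off the cone. Let $d=c_2\eps s\ell^{1-p}$ and $\vartheta=(c_2d)^p\le\eps s$, with $c_2$ small. For $|z|\le d$, the horizontal translate $\Sigma+z$ satisfies $\sigma\le2s$ in $\overline{B_\ell}\times I$ and $\sigma\le0$ on $\partial B_\ell\times I$. Note that $\log(s/\vartheta)\lesssim\log(\ell^p/\eps s)$. So \eqref{slide} gives $\sigma(x+z)\le\vartheta$ whenever $(x,t)\in\Sigma$, $|x|\le\ell/2$ and $|t-t_0|\le T/2$.

Every point with $\sigma\ge-\vartheta$ lies within distance $C\vartheta^{1/p}<d$ of $\{\sigma>\vartheta\}$. Hence $\sigma<-\vartheta$ on $\Sigma\cap(\overline{B_\ell}\times[t_0-T/2,t_0+T/2])$.

Now take $m=-k/\cosh\kappa(t-t_0)$ in Lemma \ref{barrier}, and increase $k$ from $\vartheta/2$ to $(1-C\eps)|c+\eps s|$. At the heights $t_0\pm T/2$ we have $|m|\le\vartheta/2$ throughout. Again no contact is possible, and we obtain $\sigma\le c+C\eps s$ at height $t_0$.
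\end{proof}

\begin{prop}\label{key}
There are $\eta,\delta_0>0$ such that the following holds. Suppose that a translating graph $\Sigma$ over $B_\rho$ is $s$-trapped in $Q_\rho$, where $s\ge1$ and $\delta=s\rho^{-p}\le\delta_0$. Then there is a caloric $\tau$ in $Q_{2\rho/3}$ with $|\tau|\lesssim s$ and
\[
|\sigma(x)-\tau(y,t)|\lesssim\delta^\eta s
\]
whenever $(x,t)\in\Sigma\cap Q_{\rho/2}$, $y\in\Cone$ and $|x-y|\lesssim s^{1/p}$.
\end{prop}

\begin{proof}
Let $\varrho=\delta^{1/(10p)}$, and note that $1/\rho\le\delta^{1/p}$. On $r\ge\varrho^2\rho$, \eqref{f} gives
\[
|f_t-\D f|\lesssim s\rho^{-2}\big(\varrho^{-8}\delta^{2/p}+\varrho^{-4-2p}\delta\big)\lesssim s\varrho\rho^{-2}.
\]
Let $\tau$ be given by Lemma \ref{approx} in $Q_{3\rho/4}$. It is bounded and H\"older continuous in $Q_{2\rho/3}$, and the conclusion holds for $r\ge\varrho\rho/4$.

Given $|t_0|<\rho^2/4$, put $\ell=\varrho\rho$, $T=\varrho\rho^2$ and $c=\tau(0,t_0)$. By H\"older continuity, $|\sigma-c|\le C\varrho^\alpha s$ on the part of $\Sigma$ where $\ell/2\le|x|\le2\ell$ and $|t-t_0|\le T$. We may take $\alpha<1/2$. Then Lemma \ref{slave} applies with $\eps=C\varrho^\alpha$, because $T/\ell^2=1/\varrho$ and the logarithm is $\lesssim\log(1/\varrho)$.
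\end{proof}

Each horizontal slice of $\Sigma$ separates $\{\sigma>s\}$ from $\{\sigma<-s\}$. So every $(y,t)\in Q_{\rho/4}$ with $y\in\Cone$ has a companion $(x,t)\in\Sigma$ as in the proposition. By H\"older continuity, evaluating a caloric polynomial of size $s$ at $x$ rather than at $y$ changes it by $O(\delta^\eta s)$. We use both facts without further comment.

\section{Existence of entire translating graphs}\label{sec:ex}

Fix $a>0$. Let $\Pol$ be the span of the $h_j$ with $d_j<2$, and let $d$ be the largest of these degrees. For $P=\sum c_jh_j$ put $\|P\|_\rho^2=\sum c_j^2\rho^{2d_j}$.

On a ball, the Dirichlet problem for \eqref{te} has a unique solution for all continuous data (see \cite[\S5]{Wa}). By the comparison principle, the solution depends continuously on the data in the supremum norm. For $q\in\Pol$ let $\Sigma_q$ be the graph of the solution on $B_R$ with boundary values
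\[
\frac{\sigma-q}{a}-\frac{R^2}{2N}.
\]
Thus $\sigma=aU+q$ on $\partial\Sigma_q$.

\begin{lem}\label{start}
If $R$ is large and $\|q\|_R\le R^2$, then $|\sigma-aU-q|\lesssim R^{2-\eta}$ on $\Sigma_q\cap Q_R$.
\end{lem}

\begin{proof}
On $\partial\Sigma_q$ we have $|\sigma|\lesssim R^2+|t|$. We slide the barriers of Lemma \ref{barrier}, with $\ell=R$, $\eps=\eps_0$ and arbitrary $t_0$, from both sides. This gives $|\sigma|\lesssim R^2+|t|$ on all of $\Sigma_q$.

Let $\varrho=R^{-\omega}$ with $\omega$ small, and let $\Sigma'$ be the part of $\Sigma_q$ where $r\ge\varrho^2R$ and $|t|\le R^2\log^2R$. Write its points as $(y+v\nu(y),t)$, and put $f=v/\Phi$. By \eqref{sigma}, $f=\sigma+O(R^{2-\eta})$. For a small $\eta_1>0$ let
\[
g=R^{2-\eta_1}\Big(2-\frac{r^2}{R^2}\Big)\cosh\frac{t}{R^2}+R^2\log^3R\,\Big(\frac{\varrho^2R}{r}\Big)^{N-2}.
\]
Then $g_t-\D g\ge R^{-\eta_1}$, and $|f-aU-q|<g$ on $\partial\Sigma'$.

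Suppose that $(f-aU-q)/g$ has a maximum $k>1$ on $\Sigma'$. Then $\Sigma_q$ touches the graph of $\bar v=\Phi(aU+q+kg)$ from the side of smaller $v$ at an interior point. At that point $kg\lesssim R^2\log^2R$, and the derivatives of $kg$ satisfy the corresponding scaled bounds. As in \eqref{f}, since $p>2$ and $\omega$ is small, we get
\[
|\bar v_{tt}+\mathcal Q(\bar v)|\lesssim\Phi R^{-\eta},
\]
with $\eta$ independent of $\eta_1$. The function $aU+q$ is caloric. So for $\eta_1<\eta$ the graph of $\bar v$ is a strict supersolution there, which is impossible.

The lower bound is proved in the same way. This gives the lemma for $r\ge\varrho R/4$ and $|t|\le2R^2$. Lemma \ref{slave} extends it to smaller $r$, exactly as in Proposition \ref{key}.
\end{proof}

A component of $q$ of degree less than $2$ grows relative to $aU$ when we pass to smaller scales, and the nonlinear terms create such components at every scale. We choose $q$ so that they cancel.

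\begin{thm}\label{exist}
Let $\Cone\subset\Real^n$ be a regular, strictly stable and strictly minimizing hypercone. For every $a>0$ there is an entire solution $u_a$ of \eqref{te} whose graph satisfies
\begin{equation}\label{E}
|\sigma-aU|\lesssim(1+|X|)^\mu\qquad\text{for some }\mu<2.
\end{equation}
It has blow-down $\Cone$, it is neither convex nor concave, and it is invariant under every orthogonal map preserving $E_+$. Different values of $a$ give non-congruent graphs.
\end{thm}

\begin{proof}
Fix $d<\mu<\mu'<2$, with $\mu$ so close to $2$ that the errors in Lemma \ref{start} and in Proposition \ref{key} (with $s$ comparable to $\rho^2$) are $o(R^\mu)$ and $o(\rho^\mu)$. Let $\rho_k=\theta^kR$, where the small constant $\theta$ is chosen below.

Suppose that $\Sigma_q$ is $C\rho_k^2$-trapped in $Q_{\rho_k}$. Let $P_k=P_k(q)\in\Pol$ be the least squares approximation of $\sigma-aU$ on the slice
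\[
\Sigma_q\cap\{t=0,\ \rho_k/4<|x|<\rho_k/2\}.
\]
By Lemma \ref{reg} this slice is a graph over $\Cone$ with small scaled norms. Therefore $P_k$ depends continuously on $q$, and
\begin{equation}\label{proj}
\|P_k-P\|_{\rho_k}\lesssim\sup_{\Sigma_q\cap Q_{\rho_k}}|\sigma-aU-P|\qquad\text{for all }P\in\Pol.
\end{equation}
Consider the conditions
\begin{equation}\label{ind}
\sup_{\Sigma_q\cap Q_{\rho_k}}|\sigma-aU-P_k|\le\rho_k^\mu,\qquad \|P_k\|_{\rho_k}\le M\rho_k^\mu .
\end{equation}

We claim that there are constants $\theta$ and $C_1$, independent of $M$, with the following property. If \eqref{ind} holds and $\rho_k\ge\rho_*(a,M)$, then the first condition in \eqref{ind} holds for $k+1$, and
\begin{equation}\label{step}
\|P_{k+1}-P_k\|_{\rho_k}\le C_1\rho_k^\mu .
\end{equation}
Indeed, Proposition \ref{key} gives a caloric $\tau$ with $\sigma=\tau+o(\rho_k^\mu)$. Hence $|\tau-aU-P_k|\le2\rho_k^\mu$ in $Q_{\rho_k/4}$. Lemma \ref{taylor} with exponent $\mu'$ gives $P'\in\Pol$ such that $\|P'\|_{\rho_k}\lesssim\rho_k^\mu$ and
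\[
|\sigma-aU-P_k-P'|\lesssim\theta^{\mu'}\rho_k^\mu\quad\text{on }\Sigma_q\cap Q_{\rho_{k+1}}.
\]
By \eqref{proj}, the same bound holds for $\|P_{k+1}-P_k-P'\|_{\rho_{k+1}}$. Since $\|\cdot\|_{\rho_k}\le\theta^{-d}\|\cdot\|_{\rho_{k+1}}$ and $d<\mu<\mu'$, the claim follows for small $\theta$. We also require $\theta^{d-\mu}>2$, and we fix $M=2C_1$.

Define open sets
\begin{align*}
\Op_0&=\{q:\|q\|_R<R^2,\ \|P_0(q)\|_R<MR^\mu\},\\
\Op_{k+1}&=\{q\in\Op_k:\|P_{k+1}(q)\|_{\rho_{k+1}}<M\rho_{k+1}^\mu\}.
\end{align*}
We show by induction, as long as $\rho_k\ge\rho_*$, that \eqref{ind} holds on $\overline{\Op_k}$, that $\|P_k\|_{\rho_k}=M\rho_k^\mu$ on $\partial\Op_k$, and that $\deg(P_k,\Op_k,0)=1$.

For $k=0$ this follows from Lemma \ref{start} and \eqref{proj}, which give $\|P_0(q)-q\|_R=o(R^\mu)$. Assume it for $k$. By \eqref{step}, the linear homotopy from $P_k$ to $P_{k+1}$ does not vanish on $\partial\Op_k$. Moreover, on $\partial\Op_k$,
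\[
\|P_{k+1}\|_{\rho_{k+1}}\ge\theta^d(M-C_1)\rho_k^\mu>M\rho_{k+1}^\mu .
\]
So $\overline{\Op_{k+1}}\subset\Op_k$, and excision completes the induction.

In particular the last of these sets is not empty. For $q$ in it, \eqref{ind} holds at every scale between $\rho_*$ and $R$. So \eqref{E} holds on $\Sigma_q\cap Q_R$, with a constant independent of $R$.

Since $\mu<2$, it follows that the solution $u$ satisfies $|u(x)|\lesssim1+|x|^p$ whenever $(x,u(x))\in Q_R$. Also $u$ vanishes at some point of a fixed ball. By continuity, $u$ is bounded on each compact set, uniformly for large $R$. The interior gradient estimate \cite{CM} and Schauder theory give a subsequence converging to an entire solution $u_a$ which satisfies \eqref{E}.

The whole argument can be carried out in the subspace of those $q\in\Pol$ that are invariant under the orthogonal maps preserving $E_+$. Then $\Sigma_q$ and $P_k(q)$ are invariant, and so is $u_a$.

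Finally, \eqref{E} implies \eqref{intro}, so $\rho^{-p}u_a(\rho x)\to\sigma(x)/a$ locally uniformly. Since $p>2$ and $\sigma$ changes sign, the remaining assertions follow.
\end{proof}

\section{Classification of entire translating graphs}\label{sec:cl}

We first compare two entire solutions that satisfy \eqref{E} with the same $a>0$. Fix a small $\omega>0$, depending on $\Cone$ and $\mu$. For large $|X|$, we call $\{|x|\ge|X|^{1-\omega}\}$ the \emph{outer region} and its complement the \emph{axial region}. In the outer region such a solution is a graph $v$ over $\Cone\times\Real$. Interpolating between \eqref{E} and the derivative bounds of Lemma \ref{reg}, we find that there
\begin{equation}\label{vt}
v_t=a\Phi\,\big(1+O(|X|^{-\eta})\big).
\end{equation}

\begin{prop}\label{uniq}
Let $\Cone$ be as in Theorem \ref{exist}, and let $u_1,u_2$ be entire solutions that satisfy \eqref{E} with the same $a>0$. Then either $u_1=u_2$, or there is a nonzero homogeneous $P\in\Pol$ such that in the outer region
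\[
(v_1-v_2)/\Phi=P+O(|X|^{\deg P-\eta}).
\]
\end{prop}

\begin{proof}
By \eqref{E}, we have $|X|^2\lesssim|x|^p$ on both graphs $\Sigma_1,\Sigma_2$ when $|X|$ is large. Fix such a point $(x,t)$, and consider the parabolic box of size $c_1|x|$ around it. In this box $\sigma$ varies on the $\Sigma_i$ by $O(|x|^2+|X|^\mu)=o(|x|^p)$. By Lemma \ref{reg}, both $\Sigma_i$ are graphs over the cylinder on the leaf through $x$, with scaled norms $o(1)$.

Hence, outside a compact set, each slice $\{u_1=t\}$ is the normal graph of a function $w=o(|x|)$ over $\{u_2=t\}$. In the outer region $|w|$ is comparable to $|v_1-v_2|$. Say that $(\mathrm A_b)$ holds if $|w|\lesssim|X|^{b+\beta}G_{-\beta}$ for large $|X|$. By \eqref{E}, $(\mathrm A_\mu)$ holds.

\emph{Step 1. If the bound $(\mathrm A_b)$ holds in the outer region, then it holds everywhere.}
In the axial region put
\[
g=G_{-\beta}\big(|t|^{(b+\beta)/2}+\eps|t|^A\big),
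\]
with $A$ so large that $w/g\to0$ at infinity. Suppose that $w/g$ has a positive maximum $k$ at an interior point far from the origin. Then $\Sigma_1$ touches the hypersurface obtained by moving the slices of $\Sigma_2$ a distance $kg$.

Write both as graphs over the leaf through the contact point. There $kg=w=o(|x|)$ and $|x|^2=o(|t|)$. So \eqref{v} and Lemma \ref{G} show that the second hypersurface is a strict supersolution, with margin $(c-o(1))kg/|x|^2$. This is impossible.

Thus $w/g$ is bounded above by its values on the boundary of the axial region and on a fixed compact set. Argue in the same way for $-w$, and let $\eps\to0$.

\emph{Step 2. If $(\mathrm A_b)$ holds with $-\beta\le b<2$, then there is $P\in\Pol$ of degree at most $b$ such that $f=(v_1-v_2)/\Phi=P+O(|X|^{b-\eta})$ in the outer region. Here $\eta$ does not depend on $b$.}
Let $\varrho=\rho^{-\omega}$. On $Q_\rho\cap\{r\ge\varrho^2\rho\}$ we have $|f|\lesssim\rho^b(\rho/r)^\beta$. By \eqref{v} and the interior estimates for differences,
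\[
|f_t-\D f|\lesssim\rho^b(\rho/r)^\beta r^{-2}(r^{-2}+\rho^2r^{-p})\lesssim\varrho\rho^{b-2}.
\]
Apply Lemma \ref{approx} at each dyadic scale. Consecutive approximations differ by $O(\rho^b\varrho^\alpha)$ for $r\ge\varrho\rho$, and by H\"older continuity also for smaller $r$. Lemma \ref{sum} now gives $P$.

We start from $b=\mu$ and alternate Steps 2 and 1. After finitely many repetitions, we reach either the second alternative of the proposition or the bound $(\mathrm A_{-\beta})$, that is, $|w|\lesssim|x|^{\gamma-\beta}$.

\emph{Step 3. The bound $(\mathrm A_{-\beta})$ implies $u_1=u_2$.}
The function $H=(1+|Du_2|^2)^{-1/2}$ is a positive solution of the Jacobi equation
\[
\Delta H-\langle e_{n+1},\nabla H\rangle+|A|^2H=0
\]
on $\Sigma_2$; compare \cite{Sh}. By \eqref{vt}, $H$ is comparable to $\Phi$ in the outer region. Let $\beta'=\beta/p$. By Lemma \ref{G} and the first paragraph of this proof, the function
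\[
G_{\beta'}|t|^{-\beta'/2}-\eps G_{-\beta}|t|^A
\]
is a subsolution of the Jacobi equation in the axial region. For large $A$ it is negative near infinity. Apply the maximum principle to its quotient by $H$, and let $\eps\to0$. We obtain, for all large $|X|$,
\[
H\gtrsim|x|^\gamma(|x|/|X|)^{\beta'}\gtrsim|x|^{\gamma-\beta/2}.
\]

Therefore $u_2$ changes by $O(|x|^{-\beta/2})$ along the normal segment joining $\{u_2=t\}$ to $\{u_1=t\}$. So $u_1-u_2\to0$ at infinity, and the comparison principle gives $u_1=u_2$.
\end{proof}

For the rest of the paper, $\Cone$ is a minimizing quadratic cone
\[
\Cone=\{(x',x'')\in\Real^{k+1}\times\Real^{l+1}:\ l|x'|^2=k|x''|^2\},\qquad n=k+l+2 .
\]
This means that either $n\ge9$ and $k,l\ge1$, or $n=8$ and $k,l\ge2$. These cones are strictly stable and strictly minimizing \cite{HS,La}; see also \cite{ES}. Either side may be chosen as $E_+$.

The link is a product of two spheres, and its spectrum shows the following \cite{SS}. We have $2<p\le3$, and the caloric polynomials of degree at most $p$ are spanned by
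\[
1,\qquad \Phi^{-1}z\cdot\nu,\qquad U,\qquad \Phi^{-1}Zy\cdot\nu,
\]
of degrees $0$, $p-1$, $2$ and $p$ respectively. Here $y$ is the point of $\Cone$, $z\in\Real^n$, and $Z$ is a skew matrix whose two diagonal blocks vanish.

\begin{lem}\label{rate}
If an entire solution has blow-down $\Cone$, then $|\sigma|\lesssim(1+|X|)^{p-\eps}$ on its graph for some $\eps>0$.
\end{lem}

\begin{proof}
Choose $\eps<1$ so that $p$ is the only exceptional number in $[p-\eps,p+\eps]$. For $Z$ as above, in a small closed ball, let
\[
e(\rho)=\min_Z\ \rho^{-p}\max\Big(1,\sup_{\Sigma\cap Q_\rho}|\sigma(e^Zx)|\Big),
\]
and let $Z_\rho$ be a minimizer. By hypothesis $e(\rho)\to0$.

If a slice of $\Sigma$ is close to two rotated cones in an annulus, then those cones are close to each other. Hence $Z_\rho\to0$, and for large $\rho$
\begin{equation}\label{Z}
|Z_\rho-Z_{\rho'}|\lesssim e(\rho)+e(\rho')\qquad(\rho\le\rho'\le2\rho).
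\end{equation}
It therefore suffices to show that $\rho^\eps e(\rho)$ is bounded. Then $|Z_\rho|\lesssim\rho^{-\eps}$, and the lemma follows.

Suppose that it is unbounded, and put $m(K)=\max(K,1/K)^\eps$. For large $\rho'$, choose $\rho\ge1$ at which $e(\rho)/m(\rho/\rho')$ is at least half its supremum. This gives a sequence $\rho_i\to\infty$ such that $e_i=e(\rho_i)$ satisfies
\[
\rho_i^\eps e_i\to\infty,\qquad e(K\rho_i)\le2m(K)e_i\quad\text{whenever }K\rho_i\ge1 .
\]
Let $\Sigma_i$ be $\Sigma$ rotated by $e^{Z_{\rho_i}}$, and let $s_i=e_i\rho_i^p$. By \eqref{Z}, for each fixed $K$ and large $i$, the graph $\Sigma_i$ is $CK^pm(K)s_i$-trapped in $Q_{K\rho_i}$, with $C$ independent of $K$.

Rescale parabolically by $\rho_i$. By Proposition \ref{key}, a subsequence of the functions $\sigma/s_i$ on $\Sigma_i$ converges, uniformly on bounded sets, to a caloric function $\tau$ with $|\tau|\lesssim|X|^pm(|X|)$. So $\tau$ is a polynomial, homogeneous of degree $p$. That is, $\tau=\Phi^{-1}Zy\cdot\nu$ for some $Z$.

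Since $\sigma$ is $C^1$ with $D\sigma=\Phi^{-1}\nu$ on $\Cone$, replacing $Z_{\rho_i}$ by $Z_{\rho_i}-e_iZ$ makes the supremum over $\Sigma\cap Q_{\rho_i}$ equal to $o(s_i)$. As $s_i\to\infty$, this contradicts the definition of $e_i$.
\end{proof}

\begin{lem}\label{expand}
If an entire solution has blow-down $\Cone$, then a translate of it satisfies \eqref{E} for some $a>0$.
\end{lem}

\begin{proof}
Suppose that $|\sigma|\lesssim|X|^b$ on $\Sigma$ for large $|X|$, where $0<b<p$. Apply Proposition \ref{key} at each dyadic scale with $s=C\rho^b$, and then Lemma \ref{sum}. We obtain a caloric polynomial $P$ of degree at most $b$ such that
\begin{equation}\label{gain}
\sigma=P+O\big(|X|^{b-\eta(p-b)}\big)\quad\text{on }\Sigma .
\end{equation}
Also, by \eqref{sigma} and the bound $|D\sigma|\lesssim|x|^{p-1}$, for fixed $z\in\Real^n$ we have on $\Sigma$
\begin{equation}\label{shift}
\sigma(x+z)=\sigma(x)+\Phi^{-1}z\cdot\nu+O(|X|^{p-1-\eta}).
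\end{equation}

We start from Lemma \ref{rate}. There is no exceptional number in $(2,p)$, so finitely many applications of \eqref{gain} give
\[
\sigma=aU+\Phi^{-1}z\cdot\nu+O(|X|^{2-\eta})
\]
for some $a\in\Real$ and $z\in\Real^n$. By \eqref{shift}, a translation removes the second term. The sets $\{u>t\}$ decrease in $t$, so $v$ is nondecreasing in $t$, and $a\ge0$.

Suppose that $a=0$. Then we continue to apply \eqref{gain}, and we remove the term of degree $p-1$ by a translation when it appears. After finitely many steps we find that $\sigma$ is bounded on $\Sigma$. This is absurd, because $\Sigma$ projects onto $\Real^n$.
\end{proof}

\begin{thm}\label{class}
Let $\Cone\subset\Real^n$ be a minimizing quadratic cone. Every entire solution of \eqref{te} with blow-down $\Cone$ has the form
\[
u(x)=u_a(x-z)+c
\]
for a unique $a>0$ and some $z\in\Real^n$ and $c\in\Real$. In particular, it is invariant under $O(k+1)\times O(l+1)$ acting about the point $z$.
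\end{thm}

\begin{proof}
By Lemma \ref{expand}, we may assume that $u$ satisfies \eqref{E} for some $a>0$. We apply Proposition \ref{uniq} to $u_1=u$ and $u_2=u_a$. If they are different, the leading term $P$ is either a constant or, when $p<3$, a function $\Phi^{-1}z\cdot\nu$.

In the second case we translate $u_2$ horizontally by $z$. Since $p-1<2$, \eqref{E} still holds, and we may assume that $\mu>p-1$ was fixed from the start. In the outer region $v_2$ changes by $z\cdot\nu+O(|X|^{-\eta})$. So the new difference has no term of degree $p-1$.

If now $P$ is a nonzero constant, we replace $u_2$ by $u_2-P/a$. By \eqref{vt}, this changes $v_2/\Phi$ by $P+O(|X|^{-\eta})$. Then $(v_1-v_2)/\Phi\to0$ in the outer region, and Proposition \ref{uniq} forces $u_1=u_2$.

The number $a$ is determined by $\rho^{-p}u(\rho x)\to\sigma(x)/a$. The symmetry follows from Theorem \ref{exist}.
\end{proof}

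\begin{cor}
Up to rigid motions, the entire translating graphs over $\Real^8$ whose blow-down is the Simons cone form exactly one family $\{u_a\}_{a>0}$. Each of them is $O(4)\times O(4)$-invariant and grows cubically.
\end{cor}

\begin{proof}
Here $k=l=3$ and $p=3$, and an isometry interchanges the two sides of the cone.
\end{proof}

\end{document}
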